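# The Mellin transform of a holonomic D-module and the existence of Hodge filtrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Mellin transform of a holonomic $D$-module $M$ on $B\times(\mathbb C^*)^r$ is a family of holonomic $D$-modules on $B$ with parameter $s\in\mathbb C^r$. We prove that if one member with real parameter is composed of polarizable Hodge modules, then so is every member with real parameter. Nothing is assumed about $M$, not even regularity. It follows that the irreducible constituents of any periodic pencil of flat connections underlie variations of Hodge structure at all real parameters. By the same method, we show that in dimension at least two the existence of such variations is detected by the monodromic specializations at infinity.

## 1. Introduction

All varieties are complex and quasi-projective, and all $D$-modules are algebraic. We say that a holonomic $D$-module is *of Hodge type* if each of its simple constituents underlies a polarizable complex Hodge module [SS]. For a flat bundle, this means that it has regular singularities and that each irreducible constituent underlies a polarizable complex variation of Hodge structure. We use the same term for local systems.

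T. Saito [Sai] and Chen–Dirks [CD] proved that the Fourier–Laplace transform of a monodromic mixed Hodge module is a mixed Hodge module, and computed its Hodge filtration. For a general mixed Hodge module, the transform carries an irregular Hodge filtration [Sab2]. These results start from a Hodge module. However, many differential equations of representation theory and enumerative geometry are only known to be transforms of *some holonomic module*. We study when such an equation has a Hodge filtration at all.

Let $B$ be a smooth variety, $T=(\mathbb C^*)^r$, and $p\colon B\times T\to B$ the projection. For a holonomic module $M$ on $B\times T$ and $s\in\mathbb C^r$, the class
$$\sum_j(-1)^j[H^jp_+(M\otimes t^s)]$$
in the Grothendieck group is effective (Lemma 3.1). We denote by $\mathrm{Mel}_s(M)$ the semisimple $D_B$-module with this class. Our main result is the following.

**Theorem 1.1** (Theorem 3.4). *Let $M$ be any holonomic $D$-module on $B\times T$. If $\mathrm{Mel}_{s_0}(M)$ is of Hodge type for one $s_0\in\mathbb R^r$, then $\mathrm{Mel}_s(M)$ is of Hodge type for every $s\in\mathbb R^r$.*

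The same holds for the property of being the Fourier–Laplace transform of a module of Hodge type (Corollary 3.5). This gives an existence theorem for irregular Hodge filtrations.

The theorem has content even when $\mathrm{Mel}_{s_0}(M)$ is a trivial connection. Etingof–Varchenko [EV1, EV2] call a family of flat connections
$$\nabla(s)=d-\sum_{j=1}^r s_j\Omega_j$$
a *periodic pencil* if it is invariant under the shifts $s_j\mapsto s_j+1$, up to gauge transformations rational in $s$. Their examples include Knizhnik–Zamolodchikov, Casimir and Dunkl connections, and equivariant quantum connections of symplectic resolutions. They show that periodic pencils share many properties with Gauss–Manin connections. We prove that they also carry Hodge structures.

**Theorem 1.2** (Theorem 4.3). *Let $\nabla(s)$ be any periodic pencil. For every $s\in\mathbb R^r$, the semisimplification of $\nabla(s)$ underlies a polarizable complex variation of Hodge structure. For $s\in\mathbb Q^r$, it is a direct summand of the complexification of a polarizable rational variation of Hodge structure.*

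**Remark 1.3.** For particular families, Hodge structures have been obtained from integral representations (Schechtman–Varchenko [SV], Belkale–Fakhruddin–Mukhopadhyay [BFM]) or from rigidity (Simpson [Si2], Godfard [Go]). Theorem 1.2 assumes neither. Another known case of Theorem 1.1 is the middle convolution [DS], where the input can be recovered from one member of the family.

In Theorem 1.1, the module $M$ itself need not be of Hodge type: it may be any pullback from $T$. For irreducible families in one parameter, we can replace it by a Hodge module.

**Theorem 1.4** (Theorem 4.5). *Let $\nabla(s)$ be a periodic pencil in one parameter, irreducible for very general $s$. Then there are an integer $m\ge1$ and a polarizable complex Hodge module $M$ on $B\times\mathbb C^*$ such that $\mathrm{Mel}_s(M)$ is the semisimplification of $\nabla(ms)$ for all real $s$.*

Finally, we return to monodromic objects. Let $Y$ be a smooth projective variety, $D$ a simple normal crossing divisor, and $V$ a local system on $Y\setminus D$. Along each component $Z_i$ of $D$, the Verdier specialization $\mathrm{Sp}_iV$ is a monodromic local system on an open subset of the normal bundle of $Z_i$.

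**Theorem 1.5** (Theorem 5.2). *Assume that $\dim Y\ge2$ and that the components $Z_1,\dots,Z_l$ of $D$ form the support of an effective ample divisor. Then $V$ is of Hodge type if and only if $\mathrm{Sp}_1V,\dots,\mathrm{Sp}_lV$ are of Hodge type.*

No condition is imposed on the extensions between the constituents of $\mathrm{Sp}_iV$, and no compatibility is required along $Z_i\cap Z_j$.

The proofs use the twistor $D$-modules of Sabbah and Mochizuki. These attach to a holonomic module $N$ a family $N^\lambda$ ($\lambda\in\mathbb C^*$) of holonomic modules and a cycle $\mathrm{Hg}(N)$ in the cotangent bundle. If $N$ is of Hodge type, this cycle is conic, but the converse is false. We apply the construction a second time, to each $N^\lambda$. If the cycles $\mathrm{Hg}(N^\lambda)$ are all conic, then the monodromy traces of $N^\lambda$ are bounded holomorphic functions of $\lambda$. They are therefore constant, and $N$ is of Hodge type (Proposition 2.5). We then show that $\mathrm{Hg}(\mathrm{Mel}_s(M))$ does not depend on the real parameter $s$ (Proposition 3.3).

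Our results are existence theorems for the simple constituents. We do not compute the Hodge filtrations, and we do not prove that periodic pencils are of geometric origin.

## 2. Twistor $D$-modules and modules of Hodge type

### 2.1. Twistor $D$-modules

We collect the results that we need from Sabbah [Sab1] and Mochizuki [M1, M2, M3]. Let $X$ be smooth. By a *twistor module* we mean an algebraic mixed twistor $D$-module on $X$ whose KMS spectra lie in $\mathbb R\times\sqrt{-1}\,\mathbb R$ (the purely imaginary case). We use the same letter $\mathscr M$ for its underlying $R$-module. We write $\mathscr M^\lambda$ for the fibre at $\lambda\in\mathbb C$, and $\eth_t=\lambda\partial_t$. For $u=(a,\alpha)\in\mathbb R\times\sqrt{-1}\,\mathbb R$ and $\lambda\neq 0$, we put
$$\epsilon_\lambda(u)=\alpha\lambda^{-1}-a-\bar\alpha\lambda .$$
In particular, $\epsilon_1(u)=2\alpha-a$ determines $u$, and it is real only when $\alpha=0$.

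A harmonic bundle $(E,\Phi,h)$, with unitary connection $\nabla_h$, has the flat connections
$$\nabla^\lambda=\nabla_h+\lambda^{-1}\Phi+\lambda\Phi^\dagger\qquad(\lambda\in\mathbb C^*).$$

**Proposition 2.1** (see [Sab1], [M1], [M2], [M3]).

(i) *A twistor module is flat over the $\lambda$-line. For $\lambda\ne0$, $\mathscr M^\lambda$ is a holonomic $D_X$-module. The fibre $\mathscr M^0$ is a coherent sheaf on $T^*X$ with support of dimension at most $\dim X$.*

(ii) *The map $\mathscr M\mapsto\mathscr M^1$ is a bijection from the simple twistor modules of a given weight to the simple holonomic modules. Let $Z^\circ$ be a smooth open subset of the support on which $\mathscr M^1$ is a flat bundle. On $Z^\circ$, the module $\mathscr M$ is given by a harmonic bundle, with $\mathscr M^\lambda=(E,\nabla^\lambda)$ and $\mathscr M^0=(E,\Phi)$.*

*At a puncture $x=0$ of a curve in $Z^\circ$, let $d\mathfrak a+\alpha\,dx/x$ be the polar parts of the eigenvalues of $\Phi$. Then $\mathscr M^\lambda$ has exponential factors $\mathfrak a/\lambda$ and exponents $\epsilon_\lambda(a,\alpha)$, with real numbers $a$ independent of $\lambda$.*

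(iii) *Twistor modules are preserved by tensor product with unitary local systems, by localization $[*D]$, by nearby cycles, and by the cohomology of projective direct images. The last operation commutes with taking the fibre at any $\lambda\in\mathbb C$.*

(iv) *Let $D=\{t=0\}$ be smooth. Near each value of $\lambda$, the modules $\mathscr M[*D]$ and $\mathscr M(*D)$ have increasing $V$-filtrations with discrete jumps, which agree in indices $c\le0$. The graded pieces are sums of twistor modules $\psi_u$ on $D$, on which $\eth_tt$ has the single eigenvalue $\lambda\epsilon_\lambda(u)$. Only finitely many $u$ occur modulo $\mathbb Z\times0$. For $\mathscr M[*D]$, the map $t\colon V_c\to V_{c-1}$ is bijective for $c\le0$, and $\eth_t\colon\mathrm{gr}_c^V\to\mathrm{gr}_{c+1}^V$ is bijective for $c>-1$.*

(v) *The local system of a tame harmonic bundle with purely imaginary residue eigenvalues is semisimple. Two such harmonic metrics on one local system differ by a flat automorphism.*

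(vi) *The twistor module of a simple module of Hodge type is the Rees module of its Hodge filtration.*

**Definition 2.2.** Let $N$ be a simple holonomic module and $\mathscr N$ its twistor module. We define $N^\lambda$ as the semisimplification of $\mathscr N^\lambda$. We define the *Higgs cycle* $\mathrm{Hg}(N)$ as the cycle of dimension $\dim X$ of the sheaf $\mathscr N^0$ on $T^*X$. For a general holonomic module, we take the sum over its constituents.

By (i) and (ii), for any twistor module $\mathscr N$ we have
$$[\mathscr N^\lambda]=[(\mathscr N^1)^\lambda],\qquad \text{cycle of }\mathscr N^0=\mathrm{Hg}(\mathscr N^1).\tag{2.1}$$

The Higgs cycle is effective. Hence, if it is conic, the Higgs field $\Phi$ of every constituent is nilpotent. For flat bundles the converse also holds. If $N$ is of Hodge type, then by (vi) we have $[N^\lambda]=[N]$, and $\mathrm{Hg}(N)$ is conic.

### 2.2. A criterion for Hodge type

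The next two lemmas are due to Simpson [Si1, Si2]. For variations of Hodge structure, the first is the estimate used in Deligne's finiteness theorem [De].

**Lemma 2.3.** *Let $\gamma$ be a loop in a complex manifold and $n\ge1$. There is a constant $C(\gamma,n)$ such that the monodromy $\rho$ of every harmonic bundle of rank $n$ with nilpotent Higgs field satisfies $|\mathrm{tr}\,\rho(\gamma)|\le C(\gamma,n)$.*

*Proof.* On a disc, Simpson's main estimate bounds the norm of a nilpotent Higgs field, relative to the Poincaré metric, by a constant depending only on $n$. We take $\gamma$ smooth and cover it by coordinate polydiscs. This bounds $\int_\gamma|\Phi+\Phi^\dagger|_h$. Since $\nabla_h$ is unitary, the norm of $\rho(\gamma)$ is at most the exponential of this integral. ∎

**Lemma 2.4.** *Let $(E,\Phi,h)$ be a tame harmonic bundle with nilpotent residues. If the character of the monodromy of $\nabla^\lambda$ is independent of $\lambda$, then $\nabla^1$ underlies a polarizable complex variation of Hodge structure.*

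*Proof.* Take $\theta$ with $|\theta|=1$ which is not a root of unity. The metric $h$ is tame harmonic with nilpotent residues for both $\nabla^1$ and $\nabla^\theta$. By Proposition 2.1(v), there is a flat isometry $g\colon(E,\nabla^\theta)\to(E,\nabla^1)$.

Comparing the unitary and the self-adjoint parts of the connections, we get $\nabla_hg=0$ and $g\Phi=\theta\Phi g$. The eigenbundles $E_\mu$ of $g$ are thus orthogonal and $\nabla_h$-parallel, and $\Phi$ maps $E_\mu$ to $E_{\theta\mu}\otimes\Omega^1$. We number each string $\mu,\theta\mu,\theta^2\mu,\dots$ by decreasing consecutive integers. This gives a Hodge decomposition, polarized by $h$ with alternating signs. ∎

**Proposition 2.5.** *Let $N$ be holonomic. Assume that $\mathrm{Hg}(N^\lambda)$ is conic for all $\lambda$ in a dense subset $\Lambda\subset\mathbb C^*$ containing $1$. Then $N$ is of Hodge type.*

*Proof.* By effectivity, we may assume that $N$ is simple. Let $(E,\Phi,h)$ be its harmonic bundle on $Z^\circ$, of rank $n$, and let $\rho^\lambda$ be the monodromy of $\nabla^\lambda$. Since $1\in\Lambda$, the Higgs field $\Phi$ is nilpotent. Hence the harmonic bundle is tame with nilpotent residues, and $N$ is regular.

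Let $\lambda\in\Lambda$. The semisimplification of $(E,\nabla^\lambda)$ has its own harmonic metric on $Z^\circ$, which is in general different from $h$. By assumption, the Higgs field of this new metric is nilpotent. Lemma 2.3 gives
$$|\mathrm{tr}\,\rho^\lambda(\gamma)|\le C(\gamma,n)\qquad(\lambda\in\Lambda,\ \gamma\in\pi_1(Z^\circ)).$$
The function $\lambda\mapsto\mathrm{tr}\,\rho^\lambda(\gamma)$ is holomorphic on $\mathbb C^*$. It is bounded by the density of $\Lambda$, so it is constant by Liouville's theorem. Now Lemma 2.4 applies. ∎

## 3. The Mellin transform

### 3.1. The Higgs cycle of the Mellin transform

For $r=1$, the direct image $p_+(M\otimes t^s)$ is the complex
$$M\xrightarrow{\ t\partial_t+s\ }M$$
in degrees $-1$ and $0$. Here $M$ is regarded as a sheaf on $B$.

**Lemma 3.1.** *The class of $p_+(M\otimes t^s)$ is effective.*

*Proof.* We integrate one variable at a time, so we may assume that $r=1$ and that $M$ is simple. If $t\partial_t+s$ is injective, the assertion is clear. Otherwise its kernel $K$ gives a nonzero morphism $K\boxtimes O_Tt^{-s}\to M$. Then $M\simeq K'\boxtimes O_Tt^{-s}$ for a simple module $K'$. Since $\chi(\mathbb C^*)=0$, the class is zero, for every value of the parameter. ∎

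In the rest of this subsection, we assume that $r=1$. We put $D=B\times\{0,\infty\}$ and write $\bar p\colon B\times\mathbb P^1\to B$ for the projection. Let $\mathscr M$ be the sum of the twistor modules of the constituents of $M$.

For real $s$, the local system of $t^s$ is unitary. Its twistor module $\mathscr L_s$ has a generator $e$ with $t\eth_te=\lambda se$. We set
$$\mathscr M_s=(\mathscr M\otimes\mathscr L_s)[*D].$$

We call $(\lambda,s)$ *non-resonant* if $\epsilon_\lambda(u)\notin\mathbb Z$ for every $u=(a,\alpha)$ with $\alpha\ne0$ that occurs for $\mathscr M_s$ along $D$. Every pair $(1,s)$ is non-resonant. If one of $\lambda$ and $s$ is fixed, only countably many values of the other are excluded.

**Lemma 3.2.** *If $(\lambda,s)$ is non-resonant, then*
$$[\mathrm{Mel}_s(M^\lambda)]=\sum_j(-1)^j[(H^j\bar p_+\mathscr M_s)^\lambda].\tag{3.1}$$
*Consequently, $\mathrm{Mel}_s(M^\lambda)\simeq\mathrm{Mel}_s(M)^\lambda$.*

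*Proof.* We first check that $\mathscr M_s^\lambda$ is localized along $D$, say along $t=0$. By Proposition 2.1(iv), it suffices to show that $t$ is bijective on the fibre of each summand $\psi_u$ of the graded pieces.

If $\epsilon_\lambda(u)\ne0$, then $\partial_tt$ is invertible on the source and $t\partial_t$ is invertible on the target. If $\epsilon_\lambda(u)=0$, non-resonance forces $u=(0,0)$, and then $t$ is bijective by (iv). Thus $\mathscr M_s^\lambda$ is the direct image of $\mathscr M^\lambda\otimes t^s$ under the open inclusion. Formula (3.1) follows from Proposition 2.1(iii).

Now apply the operation $(\,\cdot\,)^\lambda$ to (3.1) for the pair $(1,s)$. By (2.1), the result is the right-hand side of (3.1) for $(\lambda,s)$. This proves the last assertion. ∎

The logarithmic complex in the next proof is the one that computes direct images in non-abelian Hodge theory; compare Donagi–Pantev–Simpson [DPS].

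**Proposition 3.3.** *For every holonomic $M$, the cycle $\mathrm{Hg}(\mathrm{Mel}_s(M))$ is independent of $s\in\mathbb R$.*

*Proof.* We work near $\lambda=0$. Let $\mathscr V_{c,c'}\subset\mathscr M(*D)$ be the subsheaf that equals $V_c$ along $t=0$, $V_{c'}$ along $t=\infty$, and $\mathscr M$ elsewhere. Tensoring with $\mathscr L_s$ shifts the two $V$-filtrations by $s$ and $-s$.

By Proposition 2.1(iv), the relative de Rham complex of $\mathscr M_s$ is quasi-isomorphic to its subcomplex $V_{-1}\to V_0\otimes\Omega^1_{\mathbb P^1}$. In the frame $dt/t$, this subcomplex is
$$\mathscr V_{s-1,-s-1}\xrightarrow{\ t\eth_t+\lambda s\ }\mathscr V_{s-1,-s-1}.$$
At $\lambda=0$, the parameter $s$ disappears from the differential. Put
$$\mathcal F_{c,c'}=\mathscr V_{c,c'}/\lambda\mathscr V_{c,c'},\qquad C_{c,c'}=R\bar p_*\bigl[\mathcal F_{c,c'}\xrightarrow{\ t\eth_t\ }\mathcal F_{c,c'}\bigr].$$
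We regard $C_{c,c'}$ as a complex on $T^*B$. By (3.1), (2.1) and Proposition 2.1(iii), the cycle $\mathrm{Hg}(\mathrm{Mel}_s(M))$ is the alternating sum of the cycles of the cohomology sheaves of $C_{s-1,-s-1}$.

It remains to show that this alternating sum does not change when $c$ or $c'$ crosses a jump. Since $\mathrm{gr}^V_c$ is flat over the $\lambda$-line, we have an exact sequence
$$0\to\mathcal F_{<c,c'}\to\mathcal F_{c,c'}\to\mathcal G\to0,\qquad \mathcal G=(\mathrm{gr}_c^V\mathscr M(*D))^0 .$$
By Proposition 2.1(i) and (iv), $\mathcal G$ is a coherent sheaf on $T^*B$ with support of dimension at most $\dim B$. The cone of $C_{<c,c'}\to C_{c,c'}$ is the complex defined by an endomorphism of $\mathcal G$. The kernel and the cokernel of this endomorphism have the same cycle of dimension $\dim B$, so the cone contributes zero. The argument for $c'$ is the same. ∎

### 3.2. Proof of the main theorem

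**Theorem 3.4.** *Let $M$ be holonomic on $B\times(\mathbb C^*)^r$, and let $s_0,s\in\mathbb R^r$. If $\mathrm{Mel}_{s_0}(M)$ is of Hodge type, then so is $\mathrm{Mel}_s(M)$.*

*Proof.* We may assume that $s$ and $s_0$ differ in only one coordinate. After integrating the other variables and using Lemma 3.1, we may assume that $r=1$.

Let $\Lambda$ be the set of $\lambda$ for which $(\lambda,s)$ and $(\lambda,s_0)$ are both non-resonant. It contains $1$ and has countable complement. For $\lambda\in\Lambda$, we have
$$\mathrm{Hg}\bigl(\mathrm{Mel}_s(M)^\lambda\bigr)=\mathrm{Hg}\bigl(\mathrm{Mel}_s(M^\lambda)\bigr)=\mathrm{Hg}\bigl(\mathrm{Mel}_{s_0}(M^\lambda)\bigr)=\mathrm{Hg}\bigl(\mathrm{Mel}_{s_0}(M)^\lambda\bigr).$$
The outer equalities follow from Lemma 3.2. The middle one is Proposition 3.3, applied to the holonomic module $M^\lambda$.

Since $\mathrm{Mel}_{s_0}(M)$ is of Hodge type, the last cycle equals $\mathrm{Hg}(\mathrm{Mel}_{s_0}(M))$ and is conic. Proposition 2.5 completes the proof. ∎

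### 3.3. Fourier–Laplace transforms and rational structures

We say that a holonomic module on a vector bundle is *of exponential Hodge type* if it is the Fourier–Laplace transform of a module of Hodge type. By [Sab2, Theorem 0.2], its simple constituents underlie irregular Hodge modules. In particular, they carry irregular Hodge filtrations.

**Corollary 3.5.** *If $B$ is a vector bundle over a smooth variety, then Theorem 3.4 also holds for exponential Hodge type.*

*Proof.* The Fourier–Laplace transformation along the fibres is an exact equivalence, and it commutes with $p_+(\,\cdot\otimes t^s)$. Apply Theorem 3.4 to the inverse transform of $M$. ∎

An automorphism $\sigma$ of the field $\mathbb C$ acts on the coefficients of perverse sheaves, hence on regular holonomic modules. We recall why this action $N\mapsto{}^\sigma N$ extends to all holonomic modules.

Holonomic complexes embed into enhanced ind-sheaves, compatibly with direct images, inverse images and tensor products [DK]. The essential image is characterized by local isomorphisms, on curves, with sums of exponential objects [M4]. These objects are defined over $\mathbb Q$, so $\sigma$ preserves the image. It also preserves the $t$-structure, which is defined by support conditions on the inverse images to points.

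**Corollary 3.6.** *Let $s_0,s\in\mathbb Q^r$. If ${}^\sigma\mathrm{Mel}_{s_0}(M)$ is of Hodge type for all $\sigma$, then so is ${}^\sigma\mathrm{Mel}_s(M)$.*

*Proof.* We have ${}^\sigma\mathrm{Mel}_s(M)=\mathrm{Mel}_{s'}({}^\sigma M)$, where $e^{2\pi\sqrt{-1}s_j'}=\sigma(e^{2\pi\sqrt{-1}s_j})$. The parameter $s'$ is again rational, and the same applies to $s_0$. We apply Theorem 3.4 to ${}^\sigma M$. ∎

**Lemma 3.7.** *Let $V$ be a semisimple local system such that every ${}^\sigma V$ is of Hodge type. Then $V$ is a direct summand of the complexification of a polarizable rational variation of Hodge structure.*

*Proof.* By Lemma 2.3, each monodromy trace has a bounded orbit under $\mathrm{Aut}(\mathbb C)$, so it is algebraic. The fundamental group is finitely generated, so $V$ is defined over a number field. The proof of [Si2, Theorem 5] constructs the rational variation from this fact and the Hodge structures on the conjugates of $V$. ∎

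## 4. Periodic families of flat connections

### 4.1. Hodge structures on the members

**Definition 4.1** ([EV1]). Let $B$ be connected. Let $\nabla(s)$ be flat connections on $O_B^n$ that depend polynomially on $s\in\mathbb C^r$. The family is *periodic* if there are *shift operators* $A_j\in GL_n(\mathbb C(s)\otimes O(B))$ such that
$$\nabla(s+e_j)\circ A_j(s)=A_j(s)\circ\nabla(s)\qquad(1\le j\le r).$$
The shift operators are not required to commute.

For $r=1$, the sheaf $\mathcal V=\mathbb C(s)\otimes O_B^n$ is a $D_{B\times\mathbb C^*}$-module. Vector fields on $B$ act through $\nabla(s)$, and
$$t\partial_t=-s,\qquad (tv)(s)=A(s)^{-1}v(s+1).$$
This is the algebraic Mellin correspondence of Loeser–Sabbah [LS].

**Lemma 4.2.** *There is a holonomic submodule $M\subset\mathcal V$ with $\mathbb C(s)M=\mathcal V$. For any such $M$ and any $a\in\mathbb R$, the module $\mathrm{Mel}_a(M)$ is the semisimplification of $\nabla(a)$.*

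*Proof.* Let $M$ be generated by $L=O_B[s]^n$. To prove holonomicity, we may take $B$ affine. Let $h(s)$ be a common denominator of $A^{\pm1}$. Applied to a basis of $L$, words of length at most $k$ in generators of $D_{B\times\mathbb C^*}$ give vectors with denominator $\prod_{|j|\le k}h(s+j)$. The numerators have degree $O(k)$ in $s$ and in the affine coordinates of $B$. These vectors span a space of dimension $O(k^{\dim B+1})$, so $M$ is holonomic.

Put $\pi=s-a$ and localize $\mathbb C[s]$ at $\pi$. The leading coefficients of the sections of $M\cap\pi^{-k}L$ form a decreasing sequence of flat subbundles of $L/\pi L$. Let $I$ be its limit. The generic rank of $M/\pi M$ is then $n-\operatorname{rank}I$.

This rank is the degree of the Higgs cycle over $B$, so it is independent of $a\in\mathbb R$ by Proposition 3.3. If no integer translate of $h$ vanishes at $a$, then $M=L$ after localization, and the rank is $n$. Hence $I=0$ for every real $a$. Thus $L\subset M\subset\pi^{-k}L$ after localization, for some $k$. It follows that $[M/\pi M]=[L/\pi L]$.

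Two choices of $M$ differ by holonomic $\mathbb C[s]$-torsion modules. These have zero Mellin transform by the proof of Lemma 3.1. ∎

**Theorem 4.3.** *Let $\nabla(s)$ be a periodic family.*

(i) *If $\nabla(s_0)$ is of Hodge type for one $s_0\in\mathbb R^r$, then $\nabla(s)$ is of Hodge type for all $s\in\mathbb R^r$.*

(ii) *If $\nabla(0)$ is trivial and $s\in\mathbb Q^r$, then the semisimplification of $\nabla(s)$ is a direct summand of the complexification of a polarizable rational variation of Hodge structure.*

*Proof.* Let $h$ be a common denominator of all $A_j^{\pm1}$. Choose linearly independent vectors $v_1,\dots,v_r\in\mathbb Z^r$ at which the top-degree part of $h$ does not vanish. On any line of direction $v_i$, no integer translate of $h$ vanishes identically. A product of translates of the $A_j^{\pm1}$ therefore makes the restriction to this line a periodic family in one parameter.

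Write $s-s_0=\sum c_iv_i$, and join $s_0$ to $s$ by $r$ segments with these directions. On each segment, Lemma 4.2 and Theorem 3.4 apply. This proves (i).

For (ii), take $s_0=0$, so that the $c_i$ are rational. We apply Corollary 3.6 on each segment, and then Lemma 3.7. ∎

For a pencil we have $\nabla(0)=d$, so Theorem 1.2 follows. There is also a version for confluent families.

**Corollary 4.4.** *Let $\nabla(s)$ be a periodic family on $X\times\mathbb C^*_\tau$ with*
$$\nabla(0)\simeq\bigoplus_i\bigl(O,\ d+d(\tau f_i)\bigr),\qquad f_i\in O(X).$$
*For every real $s$, the irreducible constituents of $\nabla(s)$ underlie irregular Hodge modules.*

*Proof.* Let $j$ be the inclusion into $X\times\mathbb C_\tau$. The constituents of $j_+\nabla(0)$ are Fourier–Laplace transforms of the structure sheaves of $X\times\mathbb C$ and of graphs of functions. So $j_+\nabla(0)$ is of exponential Hodge type. The functor $j_+$ is exact and commutes with the Mellin transformation. On each segment of the previous proof, we apply Corollary 3.5 to $j_+M$. ∎

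### 4.2. The Hodge module of an irreducible family

**Theorem 4.5.** *Let $\nabla(s)$ be a periodic family in one parameter, irreducible for very general $s$. Assume that one member with real parameter is of Hodge type. Then there are $m\ge1$ and a simple module $M$ of Hodge type on $B\times\mathbb C^*$ such that $\mathrm{Mel}_s(M)$ is the semisimplification of $\nabla(ms)$ for all real $s$.*

*Proof.* The unit $\det A$ is the product of a unit on $B$ and a rational function of $s$. Let $d(A)\in\mathbb Z[\mathbb C/\mathbb Z]$ be the divisor of this function modulo integer translation. We replace the period $1$ by the rank $n$ and rescale $s$. We may then assume that $n$ divides $\deg d(A)$.

Let $M$ be a simple holonomic submodule of $\mathcal V$. By irreducibility, $\mathbb C(s)M=\mathcal V$. The shift operator can be multiplied by any $g\in\mathbb C(s)^\times$. We show that $M$ is of Hodge type for a suitable choice of $g$.

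*Step 1: comparison of $M^\lambda$ with $M$.* Fix $\lambda$. By Theorem 4.3 and Lemma 3.2, we have $\mathrm{Mel}_a(M^\lambda)\simeq\nabla(a)$ for all but countably many real $a$. Choose such an $a$ transcendental over a countable field of definition of $M^\lambda$ and $\nabla$. Specialization at $a$ is then a field extension, so
$$\mathbb C(s)\otimes_{\mathbb C[s]}M^\lambda\simeq\mathcal V$$
as connections over $\mathbb C(s)$. By Schur's lemma, the shift operator of the left-hand side is $g_\lambda A$ for some $g_\lambda\in\mathbb C(s)^\times$.

*Step 2: normalization of $A$.* We use the determinant formula of Loeser–Sabbah [LS] over the generic point of $B$. It says that the divisor of the determinant of the shift operator is, modulo integer translation, the difference of the spectra of $s$ on the moderate nearby cycles at $t=0$ and $t=\infty$. By Proposition 2.1, there are thus integers $n_u$, independent of $\lambda$, with
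$$d(A)+n\,\mathrm{div}(g_\lambda)=\sum_un_u[\epsilon_\lambda(u)],\qquad d(A)=\sum_un_u[\epsilon_1(u)].\tag{4.1}$$
Here $u=(a,\alpha)$ runs over finitely many classes modulo $\mathbb Z\times0$.

For very general $\lambda$, a class $[\epsilon_\lambda(u)]$ with $\alpha\neq0$ differs from all other classes in the first equality. Hence $n$ divides $n_u$ whenever $\alpha\ne0$. These $u$ give exactly the non-real points of $d(A)$. We can therefore multiply $A$ by a rational function so that $d(A)$ has degree zero and real support. We choose $M$ again for this new $A$.

Now $n_u=0$ for $\alpha\ne0$, and (4.1) gives $\mathrm{div}(g_\lambda)=0$ in $\mathbb Z[\mathbb C/\mathbb Z]$. So $g_\lambda=c_\lambda\,k(s+1)/k(s)$ for some $c_\lambda\in\mathbb C^*$ and $k\in\mathbb C(s)^\times$. It follows that a translate of $M$ by $t\mapsto c_\lambda^{\pm1}t$ is a constituent of $M^\lambda$. Since $M^\lambda$ and $M$ have the same support and the same generic rank on it, $M^\lambda$ agrees generically with this translate.

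*Step 3: the translations are finite in number.* We claim that $M$ has a singular point in $\mathbb C^*$ over the generic point of $B$. Suppose not. Since $n>0$, the index formula shows that $M$ is irregular at $0$ or at $\infty$. The equality $\deg d(A)=0$ says that the regular parts at these two points have the same rank, so $M$ is irregular at both.

For $|\lambda|>1$, passing to $M^\lambda$ decreases the absolute values of the leading coefficients of the exponential factors at both ends. No translation of $\mathbb C^*$ does this. This proves the claim.

The singular points of $M^\lambda$ lie among those of $M$, by Proposition 2.1(ii). Thus $c_\lambda$ preserves a fixed nonempty finite set, and it takes only finitely many values.

*Step 4: conclusion.* By Step 3, uncountably many $M^\lambda$ are generically isomorphic to one another. In Proposition 2.1(ii), all $\mathfrak a$ and all $\alpha$ must then vanish. So the harmonic bundle of $M$ is tame with nilpotent residues. Its monodromy traces are holomorphic in $\lambda$ and constant on an uncountable set, hence constant. By Lemma 2.4, $M$ is of Hodge type. Lemma 4.2 identifies its Mellin transform. ∎

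## 5. Monodromic specializations

Let $Y$, $D$ and $Z=Z_1\cup\dots\cup Z_l$ be as in Theorem 1.5. We identify local systems with regular flat bundles.

Choose an equation $x$ of $Z_i$ near its generic point. Over a dense open subset $Z_i^\circ\subset Z_i$, the specialization $\mathrm{Sp}_iV$ is the local system on $Z_i^\circ\times\mathbb C^*$ defined by the nearby cycles $\psi_iV$ and their monodromy. Its constituents are external products. Hence $\mathrm{Sp}_iV$ is of Hodge type if and only if $\psi_iV$ is of Hodge type and the monodromy around $Z_i$ has eigenvalues of absolute value one.

Let $V$ be semisimple, with harmonic bundle $(E,\Phi,h)$ and twistor module $\mathscr V$. The bundle $E$ extends to a parabolic logarithmic Higgs bundle on $Y$. We recall from [M1] the fibres of the twistor module $\psi_i\mathscr V$:

- At $\lambda\ne0$, it has the same constituents as $\psi_i(V^\lambda)$.
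- At $\lambda=0$, it is the graded bundle of $E|_{Z_i^\circ}$ for the parabolic filtration, with the Higgs field induced by $\Phi$ modulo $dx/x$.

The next lemma adapts to the boundary the Lefschetz argument for spectral covers of Lasell–Ramachandran [LR] and Zuo [Z].

**Lemma 5.1.** *Assume that, for each $i$, the cycle $\mathrm{Hg}(\psi_iV)$ is conic and the monodromy around $Z_i$ has eigenvalues of absolute value one. Then $\mathrm{Hg}(V)$ is conic.*

*Proof.* We may assume that $V$ is semisimple. Let
$$a_k\in H^0\bigl(Y,\mathrm{Sym}^k\Omega_Y^1(\log D)\bigr)\qquad(k\ge1)$$
be the coefficients of the characteristic polynomial of $\Phi$. The exponents along $Z_i$ are real, so the residue of $\Phi$ there is nilpotent. The other components of $\Phi|_{Z_i}$ are nilpotent by (2.1) and the assumption on $\psi_iV$. All these components commute, so $a_k|_Z=0$.

The eigenvalues of the residue are constant along each component of $D$. Every component meets $Z$, because $Z$ supports an ample divisor and $d=\dim Y\ge2$. Hence all residues of $\Phi$ are nilpotent.

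Take a generically finite surjection $\pi\colon Y'\to Y$, with $Y'$ smooth and projective and $\pi^{-1}D$ a normal crossing divisor, over which the characteristic polynomial splits. Each root $\omega$ is integral, hence a regular section of $\pi^*\Omega_Y^1(\log D)$. As a logarithmic form on $Y'$, it has zero residues and is thus holomorphic. Since $a_k|_Z=0$, its restriction to every component of $\pi^{-1}Z$ vanishes.

Let $H$ be an ample divisor supported on $Z$, and let $\kappa$ be a Kähler form in its class. We obtain
$$\int_{Y'}\sqrt{-1}\,\omega\wedge\bar\omega\wedge\pi^*\kappa^{d-1}=\int_{\pi^*H}\sqrt{-1}\,\omega\wedge\bar\omega\wedge\pi^*\kappa^{d-2}=0 .$$
Therefore $\omega=0$, and $\Phi$ is nilpotent. ∎

**Theorem 5.2.** *The local system $V$ is of Hodge type if and only if $\mathrm{Sp}_1V,\dots,\mathrm{Sp}_lV$ are.*

*Proof.* Necessity follows from the stability of mixed Hodge modules under specialization.

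For the converse, we may assume that $V$ is semisimple. Its exponents along each $Z_i$ are real, so they have $\alpha=0$. Hence $V^\lambda$ has the same exponents there for every $\lambda$. By (2.1) and the assumption on $\psi_iV$, we have
$$[\psi_i(V^\lambda)]=[(\psi_iV)^\lambda]=[\psi_iV].$$
Thus every $V^\lambda$ satisfies the hypotheses of Lemma 5.1, and $\mathrm{Hg}(V^\lambda)$ is conic. We conclude by Proposition 2.5. ∎

The theorem can be iterated. For example, the successive specializations along a one-dimensional stratum of $\overline M_{0,n}$ give a local system on $(\mathbb C^*)^{n-4}\times M_{0,4}$.

**Corollary 5.3.** *A local system on $M_{0,n}$, $n\ge4$, is of Hodge type if and only if its specializations along all one-dimensional strata of $\overline M_{0,n}$ are of Hodge type.*

*Proof.* Only sufficiency needs proof. We prove it for all products of such moduli spaces, by induction on the dimension. Dimension one is trivial.

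In higher dimension, the boundary supports an ample divisor, and each open boundary divisor $U'$ is again such a product. Let $\chi\boxtimes V'$ be a constituent of the specialization on $\mathbb C^*\times U'$. The hypothesis implies that $\chi$ is unitary and that $V'$ satisfies the same hypothesis. So $V'$ is of Hodge type by induction, and Theorem 5.2 applies. ∎
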